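\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CV}{\mathcal V}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\RH}{\mathrm H}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
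\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Derived Hecke algebras]{Finite generation and Quillen stratification for derived Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every derived Hecke algebra of a reductive $p$-adic group, with coefficients in a Noetherian $\Z_\ell$-algebra ($\ell\neq p$), is finitely generated and finite over its center. This carries a theorem of Dat, Helm, Kurinczuk and Moss from degree zero to all degrees. In characteristic $\ell$ we also describe the simple modules of this algebra and compute its dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

Dat, Helm, Kurinczuk and Moss showed in \cite[Theorem 1.1]{DHKM} that the Hecke algebras of a reductive $p$-adic group, over a Noetherian $\Z_\ell$-algebra with $\ell\neq p$, are finite over their centers, and that these centers are finitely generated. A Hecke algebra is the degree zero part of the derived Hecke algebra of Venkatesh (\cite{Ve}). In characteristic $\ell$, the latter is nonzero in infinitely many degrees as soon as the level contains an element of order $\ell$. The results of \cite{DHKM} control one degree at a time, and leave open whether the whole algebra is finitely generated, or Noetherian. We show that it is both, for every group, every level and every $\ell\neq p$.

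\subsection{Derived Hecke algebras}

Let $F$ be a non-Archimedean local field whose residue field has order $q$ and characteristic $p$. Let $\bG$ be a connected reductive group over $F$, and put $G:=\bG(F)$. Fix a prime $\ell\neq p$. All coefficient rings are commutative, and a finite module means a finitely generated one.

For a $\Z_\ell$-algebra $R$ and a closed subgroup $H\subset G$, let $\Rep_R(H)$ be the category of smooth representations of $H$ on $R$-modules. Its Ext groups are written $\Ext^*_{RH}$, and $\RH^*(H,W):=\Ext^*_{RH}(R,W)$. The derived Hecke algebra of a compact open subgroup $K\subset G$ is
\[
\CH^*_R(G,K):=\bigoplus_{i\geq 0}\Ext^i_{RG}(R[G/K],R[G/K]),
\]
with the Yoneda product.

Venkatesh computed this algebra when $\bG$ is split, $K$ is hyperspecial, $R=\Z/\ell^a$, $q\equiv 1 \pmod{\ell^a}$, and $\ell$ does not divide the order of the Weyl group (\cite[Section 3]{Ve}). Finite generation can be read off from his answer. Gehrmann (\cite{Ge}) proved graded commutativity at hyperspecial level under weaker assumptions. Zhu has proposed to describe derived Hecke algebras by coherent sheaves on stacks of Langlands parameters (\cite{Zh1}), and has established cases of this for unramified groups (\cite{Zh2}). As these stacks are local complete intersections, his conjectures suggest finite generation in general. We know of no earlier proof of it for arbitrary $G$, $K$ and $\ell$.

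\subsection{Finite generation}

Let $\fZ_R$ be the center of the category $\Rep_R(G)$. Both $\fZ_R$ and the even part of $\RH^*(G,\Z_\ell)$ act on all the groups $\Ext^*_{RG}(V,W)$, and these actions commute with Yoneda products. In Proposition \ref{classes} we construct classes
\[
\gamma_1,\dots,\gamma_m\in \RH^*(G,\Z_\ell)
\]
of positive even degrees. They are chosen once and for all, given $G$ and $\ell$.

\begin{thm}\label{main}
Let $R$ be a Noetherian $\Z_\ell$-algebra, and let $V,W\in\Rep_R(G)$ be finitely generated. Assume that $V$ has finite projective dimension as an $R$-module. Then there are $z_1,\dots,z_u\in\fZ_R$ such that $\Ext^*_{RG}(V,W)$ is a finite module over $R[z_1,\dots,z_u,\gamma_1,\dots,\gamma_m]$.
\end{thm}

The assumption on $V$ is automatic when $R$ is a field or $\Z_\ell$, and it holds for $V=R[G/K]$ over any $R$. It cannot be dropped, even for the trivial group: over $\F_\ell[x,y]/(x,y)^2$, the Ext algebra of the residue field is free on two generators.

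\begin{cor}\label{maincor}
For $R$ and $V$ as in Theorem \ref{main}, the algebra $\Ext^*_{RG}(V,V)$ is finite over its center, and the center is a finitely generated $R$-algebra. In particular, $\CH^*_R(G,K)$ is a finitely generated, left and right Noetherian $R$-algebra for every compact open subgroup $K$.
\end{cor}

\subsection{Simple modules and dimension}\label{secstrat}

Let $k$ be an algebraically closed field of characteristic $\ell$. Fix $K$, and put $X:=G/K$ and $\CH^*:=\CH^*_k(G,K)$.

The letter $E$ always stands for an elementary abelian $\ell$-group, possibly trivial, and $\rk E$ is its dimension over $\F_\ell$. For $E\subset G$, let $\mathbf Z_E$ be its centralizer in $\bG$, and let $\rk_F\mathbf Z_E$ be the dimension of a maximal split torus of $\mathbf Z_E$. The group $Z_E:=\mathbf Z_E(F)$ acts on the fixed point set $X^E$, and we form the underived Hecke algebra
\[
\CH_E:=\End_{Z_E}(k[X^E]).
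\]
Let $\CV_E\cong E\otimes_{\F_\ell}k$ be the set of $k$-algebra homomorphisms $\RH^*(E,k)\to k$. Let $\CV_E^+\subset \CV_E$ be the complement of the subspaces $\CV_{E'}$ with $E'\subsetneq E$.

An element $h\in\CH^*$ has matrix entries $h(x,y)\in\RH^*(G_{xy},k)$, where $x,y\in X$ and $G_{xy}$ is their common stabilizer (see Section \ref{secentries}). For $\xi\in\CV_E$, define $\beta_{E,\xi}:\CH^*\to\CH_E$ by
\begin{equation}\label{beta}
\beta_{E,\xi}(h)(x,y):=\xi\big(h(x,y)|_E\big),\qquad x,y\in X^E.
\end{equation}
We write $\Irr$ for the set of isomorphism classes of simple (ungraded) modules.

\begin{thm}\label{strat}
Let $(E,\xi)$ run over representatives of the $G$-conjugacy classes of pairs with $E\subset K$ and $\xi\in\CV_E^+$. Then each $\beta_{E,\xi}$ is a surjective algebra homomorphism, and pulling back along these maps gives a bijection
\[
\bigsqcup_{(E,\xi)}\Irr(\CH_E)\xrightarrow{\ \sim\ }\Irr(\CH^*).
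\]
\end{thm}

\begin{thm}\label{dimension}
The Krull dimension of the center of $\CH^*$ equals
\[
\max_{E\subset K}\,(\rk E+\rk_F\mathbf Z_E).
\]
\end{thm}

For general linear groups the answer is explicit, with no restriction on $\ell\ne p$. Here $\Sym^a$ denotes the set of unordered $a$-tuples.

\begin{cor}\label{gln}
Let $G=\GL_n(F)$, let $K$ be a maximal compact subgroup, and let $f$ be the order of $q$ in $k^\times$. Then the simple $\CH^*$-modules are one-dimensional, and they are parametrized by
\[
\bigsqcup_{0\leq a\leq n/f}\Sym^{n-af}(k^\times)\times\Sym^a\big((k^\times/\langle q\rangle)\times k^\times\big).
\]
The center of $\CH^*$ has dimension $2n$ if $f=1$, and $n$ if $f>1$.
\end{cor}

\subsection{Growth of Ext groups}

The complexity $\cx_Q(M)$ of a finite-dimensional $k$-representation $M$ of a finite group $Q$ is the order of the pole at $t=1$ of $\sum_i\dim\Ext^i_{kQ}(M,M)\,t^i$.

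\begin{thm}\label{growth}
Let $V,W\in\Rep_k(G)$ be finitely generated and admissible. Then $\sum_i\dim\Ext^i_{kG}(V,W)\,t^i$ is a rational function. When $W=V$, the order of its pole at $t=1$ is
\[
\max_{E,U}\ \cx_E(V^U),
\]
where $E\subset G$, and $U$ runs over the open pro-$p$ subgroups normalized by $E$.
\end{thm}

The model for these results is the cohomology of finite groups, as developed by Venkov, Evens, Quillen and Alperin--Evens (\cite{Vk,Ev,Qu,AE}). Gluing cohomology classes after raising them to a power is Quillen's device; see also Broto--Kitchloo (\cite{BK}) for Kac--Moody groups. The maps \eqref{beta} are patterned on the Brauer homomorphism of Treumann--Venkatesh (\cite{TV}) and on the derived Satake map of \cite{Ve}. The finiteness theorem of \cite{DHKM} is an input to our proofs, and we do not reprove it.

\section{Preliminaries}

\subsection{Finiteness in degree zero}

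We use \cite[Theorem 1.2]{DHKM} in the following form.

\begin{thm}\label{dhkm}
Let $R$ be a Noetherian $\Z_\ell$-algebra, and let $V\in\Rep_R(G)$ be finitely generated. Then the image of $\fZ_R$ in $\End_G(V)$ is a finitely generated $R$-algebra, over which $V^L$ is a finite module for every compact open subgroup $L$.
\end{thm}

\subsection{The building}\label{secbuilding}

Let $\CB_{\mathrm{red}}$ be the reduced building of $G$ (see \cite{Ti}). Let $G^1$ be the common kernel of the absolute values of the $F$-rational characters of $\bG$. A basis of the lattice $G/G^1$ divides $\mathfrak a:=(G/G^1)\otimes\R$ into cubes. The extended building
\[
\CB:=\CB_{\mathrm{red}}\times\mathfrak a
\]
is then a contractible, locally finite polysimplicial complex. The group $G$ acts on it by cellular isometries, with finitely many orbits of cells. The stabilizer $G_\sigma$ of a cell $\sigma$ is compact and open, and every compact subgroup of $G$ fixes a point of $\CB$.

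A compact subgroup $L\subset G$ has an open normal pro-$p$ subgroup $U$. Hence its Sylow $\ell$-subgroups are finite, and they map isomorphically onto those of $L/U$. It follows that $G$ has only finitely many conjugacy classes of finite $\ell$-subgroups. We fix a power $m$ of $\ell$ that is divisible by all their orders.

For a pro-$p$ group $U$, let $e_U$ be the projection onto the $U$-fixed vectors. Compact induction is denoted by $\ind$.

\begin{prp}\label{resolution}
Let $A$ be a $\Z_\ell$-algebra, and let $V\in\Rep_A(G)$ be finitely generated. Then $V$ has a resolution of finite length whose terms are finite direct sums of representations
\[
\ind_L^G(V^U\otimes\varepsilon).
\]
Here $L$ is compact and open, $U$ is an open normal pro-$p$ subgroup of $L$, and $\varepsilon:L/U\to\{\pm1\}$ is a character.
\end{prp}

\begin{proof}
Schneider and Stuhler attach open pro-$p$ subgroups $U_\sigma^{(e)}$ ($e\geq0$) to each facet $\sigma$ of $\CB_{\mathrm{red}}$. They fix $\sigma$ pointwise, are normal in its stabilizer, and form a neighborhood basis of $1$. The complex of oriented chains on $\CB_{\mathrm{red}}$ with coefficients $\sigma\mapsto V^{U_\sigma^{(e)}}$ resolves the sum of the submodules $V^{U_x^{(e)}}$ over all vertices $x$. This is \cite[Theorem II.3.1]{SS} for complex coefficients, and \cite[Theorem 2.4]{MS} whenever $p$ is invertible (see also \cite{Vi}). For large $e$ that sum is $V$. Now tensor this resolution with the cellular chain complex of $\mathfrak a$, and group the summands according to the $G$-orbits of cells of $\CB$.
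\end{proof}

\subsection{Cohomology of finite groups}

The next lemma is the theorem of Venkov and Evens. We recall Venkov's argument, since we need the specific ring of operators that it provides.

\begin{lem}\label{venkov}
Let $P$ be a finite group with a faithful $m$-dimensional unitary representation $\rho$. Let $A$ be a Noetherian ring and $N$ a finite $A[P]$-module. Then $\RH^*(P,N)$ is a finite module over $A[c_1(\rho),\dots,c_m(\rho)]$, where the $c_i(\rho)$ are the Chern classes.
\end{lem}

\begin{proof}
The spectral sequence of the fibration $\mathrm U(m)/P\to BP\to B\mathrm U(m)$ has second page $\Z[c_1,\dots,c_m]\otimes\RH^*(\mathrm U(m)/P,N)$. As $\mathrm U(m)/P$ is a compact manifold, this page has finitely many rows and is a Noetherian $A[c_1,\dots,c_m]$-module. So the abutment is Noetherian too.
\end{proof}

For a compact subgroup $L\subset G$, let $\CV_L$ be the set of $k$-algebra homomorphisms $\RH^*(L,k)\to k$.

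\begin{lem}\label{quillen}
Let $i:E\to L$ and $i':E'\to L$ be injective homomorphisms. Suppose that $\xi\in\CV_E^+$ and $\xi'\in\CV_{E'}^+$ have the same image in $\CV_L$. Then there is an isomorphism $\varphi:E\to E'$ such that $\varphi_*\xi=\xi'$ and $i'\circ\varphi$ is $L$-conjugate to $i$. If $(E,\xi)=(E',\xi')$, then $\varphi$ is the identity.
\end{lem}

\begin{proof}
For a finite group in place of $L$, the first assertion is part of Quillen's stratification theorem (\cite[Section 10]{Qu}, \cite[Section 5.6]{Be}). Apply it to $L/U$, where $U$ is an open normal pro-$p$ subgroup, so that $\RH^*(L,k)=\RH^*(L/U,k)$. It then suffices to note that two embeddings $j,j':E\to L$ that agree modulo $U$ are $U$-conjugate, their images being Sylow $\ell$-subgroups of $j(E)U$. The last assertion holds because the fixed points in $\CV_E$ of an automorphism $\varphi$ form the subspace $\CV_{E^\varphi}$.
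\end{proof}

We also need the following two theorems, due to Carlson (\cite[Theorem 2.1]{Ca}) and to Alperin and Evens (\cite{AE}) respectively.

\begin{thm}\label{finitegroups}
Let $Q$ be a finite group.

\noindent (a) The trivial module $k$ is a direct summand of a $k[Q]$-module that has a finite filtration whose subquotients are induced from elementary abelian $\ell$-subgroups.

\noindent (b) For every finite $k[Q]$-module $M$, one has $\cx_Q(M)=\max_{E\subset Q}\cx_E(M)$.
\end{thm}

\subsection{Algebras finite over the center}

Call a $k$-algebra $\CA$ \emph{module-finite} if it is a finite module over a finitely generated central subalgebra $C$. Its simple modules are then finite-dimensional, and $C$ acts on each of them by a character. The Krull dimension of $C$ equals the Gelfand--Kirillov dimension of $\CA$ (see \cite{KL}), and we denote this number by $\dim\CA$. It is thus also the Krull dimension of the center of $\CA$. If $\CA$ contains a polynomial ring in $r$ variables, then $\dim\CA\geq r$.

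\section{Cohomology operators}

\subsection{A classifying space}\label{secoperators}

Choose an open pro-$p$ subgroup $U_0\subset G$. Let $\EE$ be the geometric realization of the simplicial set whose $j$-simplices are the elements of $(G/U_0)^{j+1}$. It is contractible, and the stabilizers of its cells are open pro-$p$ groups. Therefore, for every closed subgroup $H\subset G$, the cellular chain complex $C_*(\EE)$ over $\Z_\ell$ is a projective resolution of $\Z_\ell$ in $\Rep_{\Z_\ell}(H)$. Consequently
\[
\RH^*(H,\Z_\ell)=\RH^*(H\backslash\EE,\Z_\ell),
\]
compatibly with products, restriction and conjugation.

A class $\gamma\in\RH^{2j}(H,\Z_\ell)$ is represented by a chain map $C_*(\EE)\to\Z_\ell[2j]$. For a $\Z_\ell$-algebra $A$ and a complex $V$ in $\Rep_A(H)$, it gives the morphism
\[
V\xleftarrow{\ \sim\ }C_*(\EE)\otimes_{\Z_\ell}V\longrightarrow V[2j]
\]
in the derived category, naturally in $V$. The resulting operators on Ext groups commute with Yoneda products, and in particular with connecting maps. They are compatible with restriction to subgroups and with restriction of scalars. For finite $H$ they are the usual cup products.

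\subsection{Gluing}

\begin{lem}\label{glue}
Let $Y=Y_1\cup\dots\cup Y_r$ be an open cover of a topological space. Let $y_j\in\RH^{2i}(Y_j,\Z_\ell)$ be torsion classes that agree on pairwise intersections. Then there are a power $s$ of $\ell$ and a class $y\in\RH^{2is}(Y,\Z_\ell)$ such that $y|_{Y_j}=y_j^s$ for all $j$.
\end{lem}

\begin{proof}
Recall that a class which vanishes on each member of a finite open cover is nilpotent. We argue by induction on $r$, the case $r=1$ being trivial.

Let $y'$ be a class on $Y':=Y_1\cup\dots\cup Y_{r-1}$ that restricts to $y_j^s$ for all $j<r$. For large $a$, the class $\ell^ay'$ vanishes on each of these $Y_j$ and is thus nilpotent. After raising $y'$ to a power and enlarging $s$ accordingly, we may therefore assume that $y'$ is torsion.

On $Y'\cap Y_r$, the difference $\delta:=y'-y_r^s$ is torsion. It is also nilpotent, since it vanishes on each $Y_j\cap Y_r$. For fixed $t\geq1$, the binomial coefficient $\binom{\ell^b}{t}$ tends to $0$ in $\Z_\ell$ as $b\to\infty$. So for large $b$,
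\[
(y')^{\ell^b}=(y_r^s+\delta)^{\ell^b}=y_r^{s\ell^b}\qquad\text{on }Y'\cap Y_r.
\]
The Mayer--Vietoris sequence now provides $y$.
\end{proof}

\subsection{The classes $\gamma_i$}

For a finite group $P$ whose order divides $m$, let $\rho_P$ be the sum of $m/|P|$ copies of the complex regular representation. It is faithful of dimension $m$, and its pullback along any injective homomorphism $P'\to P$ is isomorphic to $\rho_{P'}$.

\begin{prp}\label{classes}
There are a power $s$ of $\ell$ and classes $\gamma_i\in\RH^{2is}(G,\Z_\ell)$, $1\leq i\leq m$, such that
\[
\gamma_i|_P=c_i(\rho_P)^s
\]
for every finite $\ell$-subgroup $P\subset G$.
\end{prp}

\begin{proof}
It is enough to treat one index $i$, since we may then pass to a common $s$.

Let $L$ be a compact open subgroup, $U$ an open normal pro-$p$ subgroup of $L$, and $P$ a Sylow $\ell$-subgroup of $L$. By the pullback property above, $c_i(\rho_P)$ is a stable element for $L/U$ in the sense of Cartan and Eilenberg. It therefore extends uniquely to a class
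\[
c_L\in\RH^{2i}(L/U,\Z_\ell)=\RH^{2i}(L,\Z_\ell),
\]
which is torsion. By Sylow's theorem, $c_L$ restricts to $c_i(\rho_{P'})$ on every finite $\ell$-subgroup $P'\subset L$. This property characterizes $c_L$, so these classes are compatible with restriction and conjugation.

Put $Y:=G\backslash(\EE\times\CB)$, where $\CB$ carries its barycentric subdivision. The cellular chains of $\EE\times\CB$ form another projective resolution of $\Z_\ell$. Hence the projection $Y\to G\backslash\EE$ identifies $\RH^*(Y,\Z_\ell)$ with $\RH^*(G,\Z_\ell)$.

For $0\leq j\leq\dim\CB$, let $\CB_j$ be the union of the open stars of the barycenters of the original $j$-dimensional cells. This union is disjoint. For $j\neq j'$, the intersection $\CB_j\cap\CB_{j'}$ is the disjoint union of the open stars of the edges that join the barycenter of a $j$-cell $\sigma$ to that of a $j'$-cell $\sigma'$. Each of these stars contracts to a point, equivariantly for its stabilizer. So the open sets $Y_j:=G\backslash(\EE\times\CB_j)$ cover $Y$, and there are homotopy equivalences
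\[
Y_j\simeq\bigsqcup_{\sigma}G_\sigma\backslash\EE,\qquad
Y_j\cap Y_{j'}\simeq\bigsqcup_{(\sigma,\sigma')}(G_\sigma\cap G_{\sigma'})\backslash\EE.
\]
Both unions run over finitely many orbit representatives, and the inclusions induce restriction maps up to conjugation.

The classes $y_j:=(c_{G_\sigma})_\sigma$ thus satisfy the hypotheses of Lemma \ref{glue}. We obtain a class $\gamma_i$ whose restriction to every $G_\sigma$ is $c_{G_\sigma}^s$. Since every finite $\ell$-subgroup lies in some $G_\sigma$, this class has the required property.
\end{proof}

\section{Finite generation}

\subsection{Enlarging the coefficients}

Let $R$, $V$ and $W$ be as in Theorem \ref{main}. The modules $V^U$ in Proposition \ref{resolution} are usually not finite over $R$. We therefore make the center part of the coefficient ring.

By Theorem \ref{dhkm}, there are $z_1,\dots,z_u\in\fZ_R$ that generate the image of $\fZ_R$ in $\End_G(V\oplus W)$. Form the polynomial rings
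\[
A:=R[x_1,\dots,x_u]\quad\text{and}\quad S:=A[\gamma_1,\dots,\gamma_m],
\]
where the $\gamma_i$ are treated as variables. Letting $x_i$ act as $z_i$ defines an exact functor $\Rep_R(G)\to\Rep_A(G)$, through which we regard $V$ and $W$ as objects of $\Rep_A(G)$. Then $V^U$ and $W^U$ are finite $A$-modules for all compact open $U$.

\begin{lem}\label{retract}
Restriction of scalars gives a surjective homomorphism of $S$-modules
\[
\Ext^*_{AG}(V,W)\to\Ext^*_{RG}(V,W).
\]
\end{lem}

\begin{proof}
The map is $S$-linear by Section \ref{secoperators}. The exact functors $\Rep_R(G)\to\Rep_A(G)\to\Rep_R(G)$ compose to the identity, and hence so do the induced maps on Yoneda Ext groups.
\end{proof}

\subsection{Compactly induced representations}

Call $C\in\Rep_A(G)$ \emph{good} if $\Ext^*_{AG}(C,W)$ is a finite $S$-module. Since $S$ is Noetherian, if two terms of a short exact sequence are good then so is the third. In particular, an object with a finite resolution by good objects is good.

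\begin{lem}\label{good}
Let $L$ be a compact open subgroup, $U$ an open normal pro-$p$ subgroup of $L$, and $Q:=L/U$. Let $M$ be a finite $A[Q]$-module of finite projective dimension over $A$. Then $\ind_L^GM$ is good.
\end{lem}

\begin{proof}
Truncating a resolution by finite free $A[Q]$-modules, we get a finite resolution of $M$ by finite $A[Q]$-modules that are projective over $A$. As $\ind_L^G$ is exact, we may assume that $M$ is projective over $A$.

Put $N:=\Hom_A(M,W^U)$, which is a finite $A[Q]$-module. Frobenius reciprocity and the exactness of $U$-invariants give
\[
\Ext^*_{AG}(\ind_L^GM,W)=\Ext^*_{AL}(M,W)=\Ext^*_{AQ}(M,W^U)=\RH^*(Q,N).
\]
Let $P$ be a Sylow $\ell$-subgroup of $L$. Its index in $Q$ is invertible in $A$, so we obtain an injection
\begin{equation}\label{inj}
\Ext^*_{AG}(\ind_L^GM,W)\hookrightarrow\RH^*(P,N)=\Ext^*_{AP}(M,W^U).
\end{equation}
This map is restriction to $P$, followed by composition with $M\to\ind_L^GM$ and $e_U:W\to W^U$. It is therefore $S$-linear, where $\gamma_i$ acts on the target as $c_i(\rho_P)^s$. The target is a finite $S$-module by Lemma \ref{venkov}, and hence so is the source.
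\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{retract}, it suffices to show that $V$ is good. By Proposition \ref{resolution} and Lemma \ref{good}, this will follow if $M:=V^U$ has finite projective dimension over $A$ for every open pro-$p$ subgroup $U$.

As an $R$-module, $M$ is a direct summand of $V$, so it has finite projective dimension. Hence $A\otimes_RM$, with $A$ acting on the first factor, has finite projective dimension over $A$. The Koszul complex of the operators $x_i\otimes1-1\otimes x_i$ on $A\otimes_RM$ is a resolution of the $A$-module $M$. It has length $u$, and its terms are finite sums of copies of $A\otimes_RM$. This gives what we need.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Take $W=V$. The Noetherian ring $S$ maps into the center of $\Ext^*_{RG}(V,V)$. This algebra is a finite $S$-module, and its center is an $S$-submodule.
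\end{proof}

\begin{rem}
Let $e\in\fZ_R$ be an idempotent. Suppose that for some open pro-$p$ subgroup $U$, all objects of $e\Rep_R(G)$ are generated by their $U$-fixed vectors. Then $eC_c^\infty(G,R)$ is projective over $R$, and is generated by $ee_U$ as a representation of $G\times G$. Its Ext algebra is the Hochschild cohomology of $e\Rep_R(G)$. By Corollary \ref{maincor} for $G\times G$, this derived Bernstein center is a finitely generated $R$-algebra.
\end{rem}

\subsection{Admissible representations}

\begin{proof}[Proof of Theorem \ref{growth}]
The algebra $\End_G(V\oplus W)$ is finite-dimensional. By Theorem \ref{main}, $\Ext^*_{kG}(V,W)$ is therefore a finite graded module over $\Gamma:=k[\gamma_1,\dots,\gamma_m]$. Thus its Poincar\'e series is rational, and the order of the pole at $t=1$ is the dimension of its support. For $W=V$ this is $\dim\Gamma/I$, where $I$ is the kernel of $\Gamma\to\Ext^*_{kG}(V,V)$.

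For any pair $(L,U)$ as in Lemma \ref{good}, let $I_{L,U}$ be the kernel of $\Gamma\to\Ext^*_{kL}(V^U,V^U)$. The target is finite over $\Gamma$, by restriction to a Sylow subgroup and Lemma \ref{venkov}. So $\dim\Gamma/I_{L,U}=\cx_{L/U}(V^U)$.

Since $V^U$ is a direct summand of $V|_L$, we have $I\subset I_{L,U}$. On the other hand, $I_{L,U}$ annihilates
\[
\Ext^*_{kG}(\ind_L^G(V^U\otimes\varepsilon),V)=\Ext^*_{kL}(V^U,V\otimes\varepsilon)
\]
for every sign character $\varepsilon$ of $L/U$. By Proposition \ref{resolution}, a finite product of ideals $I_{L,U}$ therefore lies in $I$. We conclude that
\[
\dim\Gamma/I=\max_{L,U}\,\cx_{L/U}(V^U).
\]
Every elementary abelian $\ell$-subgroup of $L/U$ lifts to $L$, and every pair $(E,U)$ of the theorem arises from $L=EU$. So Theorem \ref{finitegroups}(b) gives the stated formula.
\end{proof}

\section{Brauer homomorphisms}

We return to the notation of Section \ref{secstrat}. Let $A\subset S$ be the rings of the previous section for $R=k$ and $V=W=k[X]$, so that $\CH^*$ is a finite $S$-module.

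\subsection{Matrix entries}\label{secentries}

For $h\in\CH^j$ and $x,y\in X$, let $h(x,y)\in\RH^j(G_{xy},k)$ be the composition
\[
k\xrightarrow{\ 1\mapsto y\ }k[X]\xrightarrow{\ h\ }k[X][j]\xrightarrow{\ \text{coefficient of }x\ }k[j]
\]
in the derived category of $\Rep_k(G_{xy})$. Conjugation by $g\in G$ carries $h(x,y)$ to $h(gx,gy)$. We have $\CH^*=\RH^*(K,k[X])$, and the $K$-orbits on $X$ are finite. By Shapiro's lemma, the entries give an isomorphism (cf.\ \cite[Section 2]{Ve})
\begin{equation}\label{mackey}
\CH^*\xrightarrow{\ \sim\ }\bigoplus_{(x,y)\in G\backslash(X\times X)}\RH^*(G_{xy},k).
\end{equation}

Let $L$ be a compact open subgroup and $E\subset G$. For $gL\in(G/L)^E$, define $i_g:E\to L$ by $i_g(e):=g^{-1}eg$.

\begin{lem}\label{orbits}
Two points $gL,g'L\in(G/L)^E$ lie in the same $Z_E$-orbit if and only if $i_g$ and $i_{g'}$ are $L$-conjugate. The number of orbits is finite.
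\end{lem}

\begin{proof}
For $l\in L$, the equality $i_g=i_{g'l}$ means that $g'lg^{-1}\in Z_E$. Every homomorphism $E\to L$ is conjugate to one with values in a fixed Sylow $\ell$-subgroup, and this subgroup is finite.
\end{proof}

In particular, $Z_E$ has finitely many orbits on $X^E$. So $\CH_E$ is the algebra of $Z_E$-invariant matrices on $X^E\times X^E$ that are supported on finitely many orbits. Lemma \ref{orbits}, applied to the groups $G_{xy}$, shows that
\[
\Br_E(h)(x,y):=h(x,y)|_E,\qquad x,y\in X^E,
\]
defines a graded linear map
\[
\Br_E:\CH^*\to\RH^*(E,k)\otimes\CH_E.
\]
By definition, $\beta_{E,\xi}=(\xi\otimes1)\circ\Br_E$.

\begin{lem}\label{hom}
The map $\Br_E$ is an algebra homomorphism, and it sends $\gamma_i$ to $\gamma_i|_E\otimes1$.
\end{lem}

\begin{proof}
Let $h,h'\in\CH^*$ and $x,z\in X^E$. Decompose $k[X]$ according to the $E$-orbits, and recall that $\RH^*(E,-)$ commutes with direct sums. We get the finite sum
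\[
(hh')(x,z)|_E=\sum_{y\in E\backslash X}\mathrm{cor}_{E_y}^E\big(h(x,y)|_{E_y}\cdot h'(y,z)|_{E_y}\big).
\]
If $E_y\neq E$, then the corestriction $\RH^*(E_y,k)\to\RH^*(E,k)$ is zero. Indeed, the restriction map is surjective because $E_y$ is a direct factor of $E$, and its composition with corestriction is multiplication by $[E:E_y]$. Only the terms with $y\in X^E$ remain, which proves multiplicativity. The identity and the classes $\gamma_i$ have the stated images because they act naturally on all representations.
\end{proof}

\subsection{Images and kernels}

\begin{prp}\label{onto}
Let $(E_1,\xi_1),\dots,(E_t,\xi_t)$ be pairs with $E_a\subset K$ and $\xi_a\in\CV_{E_a}^+$, no two of which are $G$-conjugate. Then
\[
(\beta_{E_a,\xi_a})_a:\CH^*\to\prod_{a=1}^t\CH_{E_a}
\]
is surjective.
\end{prp}

\begin{proof}
Both sides decompose according to the $G$-orbits on $X\times X$, and the map respects these decompositions. Fix $(x,y)$, put $L:=G_{xy}$, and identify the orbit of $(x,y)$ with $G/L$. The corresponding summand of the source is $\RH^*(L,k)$, by \eqref{mackey}. That of the target has one coordinate for each index $a$ and each $Z_{E_a}$-orbit on $(G/L)^{E_a}$. On the coordinate indexed by $(a,gL)$, our map is the homomorphism $(i_g)_*\xi_a\in\CV_L$. By the Chinese remainder theorem, it suffices to show that these finitely many homomorphisms are distinct.

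Suppose that $(i_g)_*\xi_a=(i_{g'})_*\xi_b$. Lemma \ref{quillen} gives an isomorphism $\varphi:E_a\to E_b$ such that $\varphi_*\xi_a=\xi_b$ and $i_{g'}\circ\varphi$ is $L$-conjugate to $i_g$. The latter condition shows that $\varphi$ is conjugation by an element of $G$. Hence $a=b$, and then $\varphi$ is the identity. By Lemma \ref{orbits}, $gL$ and $g'L$ lie in the same $Z_{E_a}$-orbit.
\end{proof}

\begin{prp}\label{nil}
The ideal $J:=\bigcap_{E\subset K}\ker\Br_E$ is nilpotent.
\end{prp}

\begin{proof}
The ideal $J$ is graded. Let $h\in J$ have degree $j$, and let $E\subset K$. By Shapiro's lemma,
\[
\Ext^j_{kE}(k[X],k[X])=\prod_{y\in E\backslash X}\ \bigoplus_{x\in E_y\backslash X}\RH^j(E_{xy},k).
\]
The components of $h|_E$ are the classes $h(x,y)|_{E_{xy}}$, which vanish because $\Br_{E_{xy}}(h)=0$. Thus $h|_E=0$.

Let $P$ be a Sylow $\ell$-subgroup of $K$, and work in the derived category of $k[P]$-modules. By Frobenius reciprocity, $h\circ\phi=0$ for every morphism $\phi$ from a module induced from an elementary abelian subgroup to a shift of $k[X]$.

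Now let $N$ be a $k[P]$-module with a filtration $0=N_0\subset\dots\subset N_t=N$ whose subquotients are so induced. If $\phi$ is a morphism from $N$ to a shift of $k[X]$, then $h\circ\phi$ vanishes on $N_1$, and hence factors through $N/N_1$. By induction on $t$, the morphism $\phi$ is killed by every product of $t$ homogeneous elements of $J$.

By Theorem \ref{finitegroups}(a), we may choose $N$ to have $k$ as a direct summand. Then $J^t$ annihilates $\RH^*(P,k[X])$. Since $\CH^*=\RH^*(K,k[X])$ embeds into $\RH^*(P,k[X])$ as a left $\CH^*$-module, we get $J^t=0$.
\end{proof}

The kernel of $\Br_E$ depends only on the conjugacy class of $E$. Let $E$ run over representatives of the finitely many $G$-conjugacy classes of elementary abelian $\ell$-subgroups of $K$. We obtain an embedding
\begin{equation}\label{embed}
\CA:=\CH^*/J\hookrightarrow\CD:=\prod_E\RH^*(E,k)\otimes\CH_E.
\end{equation}

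\begin{lem}\label{dfinite}
The image of $S$ in $\CD$ is central, and $\CD$ is a finite $S$-module.
\end{lem}

\begin{proof}
Fix $E$. Since $k$ is infinite, we can choose $\xi\in\CV_E^+$. The homomorphism $\beta_{E,\xi}$ is surjective by Proposition \ref{onto}, and it sends each $\gamma_i$ to a scalar. Hence $\beta_{E,\xi}(A)$ is central in $\CH_E$, and $\CH_E$ is finite over it. Elements $z\in A$ have degree zero, so $\Br_E(z)=1\otimes\beta_{E,\xi}(z)$. Finally, the classes $\gamma_i|_E$ are central in $\RH^*(E,k)$, and by Lemma \ref{venkov} this ring is finite over the subalgebra they generate.
\end{proof}

\subsection{Simple modules}

\begin{proof}[Proof of Theorem \ref{strat}]
By Lemma \ref{hom} and Proposition \ref{onto}, each $\beta_{E,\xi}$ is a surjective algebra homomorphism. It therefore induces an injection $\Irr(\CH_E)\to\Irr(\CH^*)$. For two non-conjugate pairs, the same proposition gives an element of $\CH^*$ that maps to $1$ under one homomorphism and to $0$ under the other. So the images of these injections are disjoint.

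Let $M$ be a simple $\CH^*$-module. By Proposition \ref{nil} it is an $\CA$-module, and it is killed by a maximal ideal $\mathfrak m$ of $S$. Lemma \ref{dfinite} allows us to apply the Artin--Rees lemma to \eqref{embed}, and we get
\[
\CA\cap\mathfrak m^b\CD\subset\mathfrak m\CA\qquad\text{for large }b.
\]
Thus $M$ is a subquotient of the finite-dimensional $\CA$-module $\CD/\mathfrak m^b\CD$. It is therefore an $\CA$-subquotient of a simple $\CD$-module $M'$.

The algebra $\CD$ acts on $M'$ through a single factor $\RH^*(E,k)\otimes\CH_E$. The ring $\RH^*(E,k)$ is commutative modulo a nilpotent ideal, so by Schur's lemma it acts through some $\xi\in\CV_E$. Hence $\ker\beta_{E,\xi}$ kills $M'$, and with it $M$.

Choose $E'\subset E$ minimal such that $\xi$ comes from a point $\xi'\in\CV_{E'}$. Then $\xi'\in\CV_{E'}^+$. By \eqref{beta}, the matrix $\beta_{E,\xi}(h)$ is the restriction of $\beta_{E',\xi'}(h)$ to $X^E\times X^E$. Therefore $\ker\beta_{E',\xi'}\subset\ker\beta_{E,\xi}$, and $M$ is a module over $\CH^*/\ker\beta_{E',\xi'}\cong\CH_{E'}$. Conjugate pairs give the same kernel, so $M$ lies in the image of the map of the theorem.
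\end{proof}

\section{Proof of Theorem \ref{dimension}}

\subsection{The dimension of an underived Hecke algebra}

\begin{lem}\label{rank}
Let $Y$ be a nonempty $G$-set with finitely many orbits and compact open stabilizers. Then $\End_G(k[Y])$ is module-finite of dimension $r:=\rk_F\bG$.
\end{lem}

\begin{proof}
Let $C$ be the image of $\fZ_k$ in $\End_G(k[Y])=\bigoplus_{y\in G\backslash Y}k[Y]^{G_y}$. By Theorem \ref{dhkm}, $C$ is finitely generated and $\End_G(k[Y])$ is finite over it. Fix a maximal split torus $\mathbf T\subset\bG$ and a uniformizer $\varpi$ of $F$. For $\lambda\in X_*(\mathbf T)\cong\Z^r$, put $a_\lambda:=\lambda(\varpi)$.

We first bound the dimension from above. Choose an equivariant map $Y\to\CB$, and let $d$ be the pullback of the distance function. The matrices supported on $\{d\leq t\}$, for $t\geq0$, form an exhaustive algebra filtration of $\End_G(k[Y])$. By the Cartan decomposition, $G=\bigcup_\lambda\Omega a_\lambda\Omega$ for a compact set $\Omega$. So every $G$-orbit on $Y\times Y$ contains a pair $(y,a_\lambda y')$ with $y,y'$ in a fixed finite set. The elements $a_\lambda$ act on an apartment of $\CB$ as a lattice of translations of rank $r$. Hence $d(y,a_\lambda y')\geq c\,|\lambda|-c'$ for some constants $c,c'>0$. The $t$-th term of the filtration thus has dimension $O(t^r)$, and $\dim C\leq r$.

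For the lower bound, let $MN$ be a minimal parabolic subgroup of $G$, where $M$ is the centralizer of $\mathbf T$, and let $M\bar N$ be its opposite. Fix $y\in Y$. By \cite[Proposition 1.4.4]{Cas}, there is an open pro-$p$ subgroup $U$ fixing $y$ with an Iwahori decomposition $U=U_NU_MU_{\bar N}$, such that
\[
a_\lambda U_Na_\lambda^{-1}\subset U_N\quad\text{and}\quad a_\lambda^{-1}U_{\bar N}a_\lambda\subset U_{\bar N}
\]
for all dominant $\lambda$. For such $\lambda$, put
\[
T_\lambda:=e_Ua_\lambda\in\End_C(k[Y]^U).
\]
The second inclusion gives $T_\lambda v=e_{U_N}a_\lambda v$ for $v\in k[Y]^U$. The first then gives $T_\lambda T_\mu=T_{\lambda+\mu}$.

Define $M^1$ in the same way as $G^1$. The projection $k[Y]\to k[M^1N\backslash Y]$ sends $T_\lambda y$ to the orbit of $a_\lambda y$. These orbits are pairwise distinct, because $X_*(\mathbf T)$ injects into $MN/M^1N$, while the stabilizer of $y$ in $MN$ is compact and so lies in $M^1N$. Hence the $T_\lambda$ are linearly independent. Choosing $r$ linearly independent dominant cocharacters, we find a polynomial ring in $r$ variables inside $\End_C(k[Y]^U)$. This algebra is finite over $C$ by Theorem \ref{dhkm}, so $\dim C\geq r$.
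\end{proof}

\begin{lem}\label{rankE}
For every $E\subset K$, the algebra $\CH_E$ is module-finite of dimension $\rk_F\mathbf Z_E$.
\end{lem}

\begin{proof}
Since the order of $E$ is invertible in $F$, the group $\mathbf Z_E$ is smooth and its identity component $\mathbf Z_E^0$ is reductive (see \cite[Theorem 2.1]{PY}). The group $Z^0:=\mathbf Z_E^0(F)$ is open and normal of finite index in $Z_E$. By Lemma \ref{orbits}, we may apply Lemma \ref{rank} to $Z^0$ and $X^E$. Thus $\CH':=\End_{Z^0}(k[X^E])$ is module-finite of dimension $\rk_F\mathbf Z_E$.

The finite group $Z_E/Z^0$ acts on $\CH'$ by conjugation, with ring of invariants $\CH_E$. Let $C'$ be the center of $\CH'$. By Noether's theorem, $(C')^{Z_E}$ is finitely generated and $C'$ is finite over it. So $\CH'$ and $\CH_E$ are both finite over the central subalgebra $(C')^{Z_E}$, and they have the same dimension.
\end{proof}

\subsection{End of the proof}

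Since $J$ is nilpotent, the kernels of $S\to\CH^*$ and $S\to\CD$ have the same radical. Both algebras are finite over $S$, by Theorem \ref{main} and Lemma \ref{dfinite}. Therefore
\[
\dim\CH^*=\dim\CD=\max_{E\subset K}\big(\dim\RH^*(E,k)+\dim\CH_E\big).
\]
Here $\dim\RH^*(E,k)=\rk E$, and $\dim\CH_E=\rk_F\mathbf Z_E$ by Lemma \ref{rankE}. Theorem \ref{dimension} follows. \qed

\subsection{General linear groups}

\begin{proof}[Proof of Corollary \ref{gln}]
Identify $X$ with the set of $\mathcal O$-lattices in $F^n$, where $\mathcal O$ is the ring of integers of $F$. Fix a primitive $\ell$-th root of unity $\zeta$. The extension $F(\zeta)/F$ is unramified of degree $f$.

A point $\xi\in\CV_E^+$ is an injective $\F_\ell$-linear map $\Hom(E,\F_\ell)\to k$. For $E\subset G$, write the characters of $E$ on $F(\zeta)^n$ as $\zeta^{\alpha_1},\dots,\zeta^{\alpha_n}$. The $\alpha_i$ span $\Hom(E,\F_\ell)$. Hence $(E,\xi)\mapsto\{\xi(\alpha_1),\dots,\xi(\alpha_n)\}$ identifies the conjugacy classes of pairs with the multisets of $n$ elements of $k$ that are stable under multiplication by $q$. Every such class has a representative with $E\subset K$.

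Suppose that the multiset contains distinct nonzero $\langle q\rangle$-orbits with multiplicities $n_1,\dots,n_t$, and put $a:=n_1+\dots+n_t$. Then $0$ has multiplicity $n-af$, and
\[
Z_E\cong\GL_{n-af}(F)\times\prod_{i=1}^t\GL_{n_i}(F(\zeta)).
\]
The ring $\mathcal O[E]$ is a product of copies of $\mathcal O$ and $\mathcal O[\zeta]$. So $Z_E$ acts transitively on $X^E$, with maximal compact stabilizers. Thus $\CH_E$ is the tensor product of the spherical Hecke algebras of the factors. By the Satake isomorphism it is commutative, and its characters are parametrized by $\Sym^{n-af}(k^\times)\times\prod_i\Sym^{n_i}(k^\times)$. Theorem \ref{strat} now gives the stated parametrization.

Finally, $\rk E\leq t\leq a$ and $\rk_F\mathbf Z_E=n-af+a$. Equality $\rk E=a$ is attained for each $0\le a\leq n/f$. By Theorem \ref{dimension}, the dimension is the maximum of $n+(2-f)a$ over these $a$. This is $2n$ if $f=1$, and $n$ otherwise.
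\end{proof}

\end{document}
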